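# Symplectic manifolds without non-degenerate integrable systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed symplectic four-manifold carrying a smooth integrable system with non-degenerate singularities has signature at most zero, unless it is $\mathbb{CP}^2$. All types of non-degenerate singularities are allowed, with no genericity assumption. This determines the Chern numbers of such manifolds, and it yields closed symplectic manifolds of every dimension $2n\ge4$ with no non-degenerate integrable system. We also give an obstruction that persists in the presence of degenerate orbits of rank one.

## 1. Results

An *integrable system* on $(M^{2n},\omega)$ is a smooth map $F:M\to\mathbb R^n$ whose components Poisson commute and are independent almost everywhere. Its *leaves* are the connected components of its fibres. It is *non-degenerate* if the transversal linearization at every critical point is a Cartan subalgebra. Such systems are the Morse functions of the theory.

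The topological theory of integrable systems describes the leaves of a given system. An example is I. K. Kozlov's analysis of the Kovalevskaya case on $S^2\times S^2\subset so(4)^*$ [1]. We address the underlying existence question:

> Does every closed symplectic manifold carry a non-degenerate integrable system?

See [2] for the surrounding open problems. The best previous results are as follows.

* If the singularities are unrestricted, every symplectic manifold carries a smooth integrable system (Fomenko [3]).
* If hyperbolic singularities are forbidden, the closed four-manifolds that occur form a short list (Leung–Symington [4]).
* With hyperbolic singularities many more manifolds occur, for instance all products of surfaces. Zung [5] described neighbourhoods of singular leaves, and Oshemkov [6] related the critical set to the Chern classes.
* The obstructions of Fomenko and Taimanov [7] and the recent entropy theorems [8] concern a given energy level or flow, rather than the symplectic manifold.

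To my knowledge, no closed symplectic manifold had been shown to lack a non-degenerate system.

**Theorem 1.** *Let a closed connected symplectic four-manifold $M$ carry a non-degenerate $C^\infty$ integrable system. Then either $M$ is diffeomorphic to $\mathbb{CP}^2$, or $\sigma(M)\le0$, that is, $c_1^2\le 2c_2$.*

**Corollary 2.** *A pair of integers $(\chi,\sigma)$ is the Euler characteristic and signature of such a manifold if and only if either $(\chi,\sigma)=(3,1)$, or $\sigma\le0$ and $\chi+\sigma\equiv0\pmod 4$. There are simply connected projective surfaces that carry no non-degenerate system for any symplectic form.*

**Theorem 3.** *Let $n\ge2$, and let $(M^{2n},\omega)$ be closed with $c_1=-a[\omega]$ and $p_1=b[\omega]^2$ in real cohomology, where $a,b>0$. Then $M$ carries no non-degenerate integrable system. This applies to all compact complex hyperbolic manifolds of complex dimension $n$.*

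The Kovalevskaya system has degenerate orbits of rank one, although for generic parameters its points of rank zero are non-degenerate [1]. The last theorem is modelled on this situation.

**Theorem 4.** *Let $F$ be a real-analytic integrable system on a closed connected symplectic four-manifold $M$. Assume that:*

1. *every fibre is a finite union of orbits;*
2. *every point of rank zero is non-degenerate;*
3. *the leaves containing saddle–saddle points are non-degenerate and topologically stable in the sense of [5].*

*If $\pi_1(M)$ is torsion-free and word-hyperbolic, then $M$ has zero simplicial volume. In particular, compact complex hyperbolic surfaces and their blow-ups carry no such system, for any symplectic form.*

We do not settle the existence of analytic systems with arbitrary degenerate points of rank zero.

To prove Theorem 1, we express the signature through the self-intersection of the elliptic critical surface. We bound that number by following the circle action around this surface into the manifold. A Gauss–Bonnet argument restricts how the action can end.

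## 2. Characteristic classes

We use Eliasson's normal form [9]. Near any point there are Darboux coordinates $(u_i,v_i)$ and a map $q=(q_1,\dots,q_n)$ commuting with $F$. It consists of regular blocks $u_i$, elliptic blocks $u_i^2+v_i^2$, hyperbolic blocks $u_iv_i$, and focus–focus pairs. On each region where the hyperbolic coordinates $u_i$ have fixed signs, $F=\varphi\circ q$ for a local diffeomorphism $\varphi$. These maps $\varphi$ agree to first order where the regions meet. Hence $dF=A\,dq$, where $A$ is continuous, invertible and locally constant along leaves.

We prove Theorems 1 and 3 in a slightly wider setting. A *non-degenerate foliation* is a partition of $M$ into compact connected leaves which, on a saturated neighbourhood of each leaf, is given by a non-degenerate system. We call such a local system a *chart*.

The leaf space $B$ is compact and metrizable. It has dimension at most $n$, since locally it maps to $\mathbb R^n$ with finite fibres. The matrices $A$ relating different charts define a rank $n$ vector bundle $V$ over $B$. Its pullback to $M$ maps to $TM$ by $a\mapsto\sum a_iX_{F_i}$.

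The local submanifolds $\{u_i=v_i=0\}$ for elliptic blocks form a closed immersed symplectic submanifold $E$ of codimension two. The hyperbolic blocks similarly give $H$. For $n=2$, let $N_{ee},N_{eh},N_{hh},N$ be the numbers of centre–centre, centre–saddle, saddle–saddle and focus–focus points. The formulas for $c_1$ and $\chi$ below are versions of those in [6].

**Lemma 5.**

(a) *$c_1(M)=[E]-[H]$ in real cohomology.*

(b) *The normal bundle of $H$ has zero real Euler class, and the source manifold of $H$ carries a non-degenerate foliation.*

(c) *If $n=2$, $V$ is oriented and $N_{ee}=0$, then $3\sigma(M)=E\cdot E-2N$.*

*Proof.* (a) Choose a compatible almost complex structure $J$. Independent vectors spanning an isotropic subspace are complex independent. So the determinant of $V\otimes\mathbb C\to TM$ vanishes exactly on the critical set, which is $E\cup H$ up to codimension four. Its winding number is $+1$ around $E$ and $-1$ around $H$, these being the indices of a centre and a saddle. The real first Chern class of $V\otimes\mathbb C$ is zero.

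(b) The stable and unstable directions give an unordered pair of lines in the normal bundle, so its Euler class is torsion. As leaves in $H$, take the components of the preimages of leaves. Along such a component, the combination of the $dF_j$ equal to the transversal $dq_i$ is constant up to scale. By the normal form, $n-1$ complementary combinations of the $F_j$ form a chart.

(c) Regard $V$ as a complex line bundle with Chern class $\ell$. Then $\ell^2=0$, because $\dim B\le2$. Also $\ell\cdot c_1=0$ by (a), because the leaf spaces of the surfaces $E$ and $H$ are graphs. Thus $c_2(\operatorname{Hom}(V,TM))=\chi(M)$.

This bundle has a section given locally by $X_{F_1}-JX_{F_2}$, which vanishes exactly at the points of rank zero. At a product point its index is the product of the two planar indices. At a focus–focus point it is homotopic, through fields with an isolated zero, to the generator of the local circle action, so its index is $1$. Hence
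$$\chi=-N_{eh}+N_{hh}+N.$$
All intersections and double points of $E$ and $H$ are positive. So (a) and (b) give
$$c_1^2=E\cdot E-2N_{eh}+2N_{hh}.$$
Now use $3\sigma=c_1^2-2\chi$. ∎

### Reductions for Theorem 1

We may assume that $V$ is oriented. Otherwise we pass to a connected double cover, whose signature is $2\sigma(M)\ne1$.

We may assume that $N_{ee}=0$. Indeed, a *nodal trade* [4] replaces a centre–centre point by a focus–focus point without changing the symplectic manifold, and it alters the foliation only near that point. The surface $E$ is then embedded.

We use the following theorem [10]: if a closed symplectic four-manifold contains an embedded connected symplectic surface $S$ with $c_1(S)>0$ and $S\cdot S\ge0$, then it is $\mathbb{CP}^2$, an $S^2$-bundle over a surface, or a blow-up of one of these. Theorem 1 holds for those manifolds. So we may assume:

$(\ast)$ *$M$ contains no embedded symplectic sphere of square zero and no embedded symplectic torus of positive square.*

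By Lemma 5 it remains to prove
$$E\cdot E\le 2N.\tag{1}$$

## 3. Chambers

At a regular torus $T$ we identify $H_1(T;\mathbb R)$ with $V=T^*B$ by the period map. In action–angle coordinates with $\omega=dx\wedge d\theta_x+dy\wedge d\theta_y$, the covectors $dx,dy$ correspond to the $\theta_x$- and $\theta_y$-circles. We write $\wedge$ for the intersection form, so $dx\wedge dy=1$ for a positive integral basis.

A *chamber* is a component of the set of leaves that do not meet $H$. It is an oriented integral affine surface, with straight boundary consisting of elliptic circles, and with *nodes* at the focus–focus leaves. We count nodes with multiplicity. Counterclockwise transport around a node with primitive vanishing cycle $\delta$ is
$$\xi\longmapsto \xi+(\xi\wedge\delta)\,\delta.\tag{2}$$
It moves every direction weakly counterclockwise. This is the positivity of the curvature of nodes used in [4].

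By [5, Proposition 3.5], the leaves meeting $H$ are of three kinds:

* *root leaves*, which are graphs in $E$ whose vertices are centre–saddle points;
* *periodic leaves*, which consist of hyperbolic circles, cylinders and possibly focus–focus points;
* *saddle leaves*, which consist of saddle–saddle points, lines and planes.

### 3.1. Root leaves and periodic leaves

Near such a leaf $K$ there is an effective Hamiltonian circle action preserving the leaves, unique up to sign [5, §§4–6]. At a root leaf it is the rotation normal to $E$. At a periodic leaf it extends the rotation of the cylinders.

Let $y$ be its moment map, for period one. Complete $y$ to a positively oriented chart $(f,y)$ in which $K$ lies over $(0,y_0)$. A *box* $W$ is the component containing $K$ of $\{|f|\le\eta,\ |y-y_0|<\varepsilon\}$, where $\varepsilon\ll\eta\ll1$. At a root leaf we take $y_0=0$ and $y\ge0$.

For $y\ne y_0$, the level $W_y$ is a compact connected three-manifold without fixed points of the action. The critical set of $f$ on it consists of hyperbolic circles. These continue the hyperbolic circles or centre–saddle points of $K$, and their critical values are smooth functions of $y$.

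How a nearby fibre passes such a circle depends only on whether $f$ is above or below the critical value. So the part of the chambers lying in $W$ is a finite disjoint union of sets
$$\Omega=\{a(y)<f<b(y)\}.\tag{3}$$
Here $a$ is a maximum and $b$ is a minimum of critical values, so $a(y_0)=b(y_0)=0$. One of the two inequalities may be absent, in which case $\Omega$ reaches a wall $f=\pm\eta$.

### 3.2. Saddle leaves

A saddle leaf $K$ is a finite complex whose cells are its orbits. Take a chart with $F(K)=0$. The critical values near an edge $e$ form a smooth curve $\{t_e=0\}$ through $0$, with $dt_e\neq0$.

The fibre over a nearby value $c$ is assembled from copies of the faces of $K$. The four sheets at $e$ stay joined if $t_e(c)=0$. Otherwise they are joined in pairs, according to the sign of $t_e(c)$. Each nearby torus therefore has one of finitely many gluing patterns. With suitable signs for the $t_e$, the tori having a given pattern are parametrized by
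$$\Omega=\{t_e>0\text{ for all edges }e\text{ of the pattern}\}.\tag{4}$$

The cell decomposition of such a torus has four-valent vertices. Continuing edges straight through the vertices gives closed curves, which we call *bands*. Along a band $\gamma$, the covector $dt_e(0)$ is constant up to a positive factor; call it $\tau_\gamma$. Orient $\gamma$ by the flow, along its edges, of any covector $\zeta$ with $\zeta\wedge\tau_\gamma>0$.

**Lemma 6.** (a) *For tori close enough to $K$, the counterclockwise angle from $\gamma$ to $\tau_\gamma$, measured in the chart, stays in a compact subset of $(0,\pi)$.*

(b) *Every crossing of bands $\gamma,\gamma'$ has the sign of $\tau_\gamma\wedge\tau_{\gamma'}$, which is then non-zero. Every band crosses another band.*

*Proof.* Near a vertex, the torus is a component of $\{u_1v_1=c_1,\ u_2v_2=c_2\}$. We may take $c_1,c_2>0$ and $dq_1\wedge dq_2>0$. The band $|u_1|=|v_1|$ has $\tau=dq_1$ and follows the flow of $-q_2$. The band $|u_2|=|v_2|$ has $\tau=dq_2$ and follows the flow of $q_1$. This proves (b).

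The period of a band is the total $\mathbb R^2$-time along it. This time is bounded outside fixed neighbourhoods of the vertices. At each vertex it tends to infinity in the direction $\zeta$ just described, and $\zeta\wedge\tau_\gamma>0$. This proves (a). ∎

### 3.3. The boundary of a chamber

Two of the covectors $dt_e(0)$ in (4) are independent. So near $0$ the set (4) is empty, or is a curvilinear sector of angle less than $\pi$, or is the set between two Lipschitz graphs tangent to one ray.

In the last case, and in (3), $\Omega$ may have infinitely many components. All but finitely many of them stay away from the rim of the neighbourhood, and so are whole chambers. Finitely many such neighbourhoods cover the leaves meeting $H$. Thus, by adding to each component its frontier, we complete each chamber $C$ to a compact surface $\overline C$.

A boundary circle of $\overline C$ either consists entirely of elliptic circles or is made of *sides*. A side is a maximal arc over periodic leaves that is locally a graph $f=a(y)$ or $f=b(y)$. Consecutive sides are joined in one of three ways:

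* at a *tip*, where the two graphs in (3) meet;
* by an *elliptic arc*, which runs between root leaves;
* at a *corner*, which lies over a saddle leaf.

Tips and elliptic arcs are called *half-turns*.

Orient $\partial\overline C$ with $C$ on the left. Along a side, let $\lambda=\pm dy$ be the orbit class of the circle action, with the sign that is positive along the boundary. It is parallel along the side.

**Lemma 7.** *Let $\lambda_-$ and $\lambda_+$ belong to the incoming and outgoing sides at a corner. The counterclockwise angle $\theta$ from $\lambda_-$ to $\lambda_+$ lies in $(0,\pi]$, and the classes of all bands lie in this closed angle.*

*Proof.* Near the corner, each side lies on curves $t_e=0$ tangent to it. The corresponding bands are simple curves that collapse onto hyperbolic circles. By Lemma 6(a), their classes are $\lambda_-$ and $\lambda_+$. Let $\tau_\pm$ be their covectors.

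Every $\tau_\gamma$ is non-negative on the tangent cone of $\Omega$. Hence $\tau_-\wedge\tau_\gamma\ge0$ and $\tau_\gamma\wedge\tau_+\ge0$. Lemma 6(b) gives
$$\lambda_-\wedge\gamma\ge0,\qquad \gamma\wedge\lambda_+\ge0$$
for every band, and the first inequality is strict for some band. So $\lambda_-\wedge\lambda_+\ge0$, and $\lambda_+$ is not a positive multiple of $\lambda_-$. ∎

### 3.4. Gauss–Bonnet

The next argument adapts Milnor's [11]. We lift directions to angles in $\mathbb R$. Elements of $\widetilde{SL}_2(\mathbb R)$ act by increasing maps commuting with the shift by $\pi$. Their displacement functions $h(\alpha)-\alpha$ therefore oscillate by less than $\pi$.

Along a boundary circle containing sides, define a covector field $\xi$ as follows. It equals $\lambda$ on the sides. It turns counterclockwise by $\pi$ at each half-turn and by $\theta$ at each corner.

**Lemma 8.** *Suppose that $C$ has a half-turn and $m$ nodes. Then $\overline C$ is a disc. Developed once around the boundary, starting from an angle $\alpha$, the field $\xi$ turns monotonically to*
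$$P^{-1}(\alpha)+2\pi,\qquad P=P_1\cdots P_m,$$
*where each $P_k$ is the lift with fixed points of a map (2). In particular $P_k\ge\mathrm{id}$.*

*If $C$ has two half-turns, then it is a **strip**: its boundary consists of these and two sides, all vanishing cycles are $\pm\lambda$, and $y$ extends to a single-valued affine function on $C$.*

*Proof.* Push the boundary slightly inside and smooth it, keeping $\lambda$ positive on the tangent along the sides. We claim that $\xi$ does not wind relative to the tangent.

At a half-turn, the tangent passes once, counterclockwise, from $\lambda>0$ to $\lambda<0$. At a corner, it turns in the chart by an angle in $(0,\pi]$, up to an arbitrarily small error. By Lemma 6(a), $\lambda_-$ and $\lambda_+$ are uniformly positive on the incoming and outgoing directions throughout a neighbourhood of the corner. Since also $\theta\in(0,\pi]$, the claim follows.

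Let $\overline C$ have genus $g$ and $b$ boundary circles. Let $h_i$ be the lifted holonomy of the $i$th circle, measured against its tangent. By the claim, $h_i(\alpha)\le\alpha$ for some $\alpha$. This holds also for an entirely elliptic boundary circle, whose conormal is parallel. Number the circles so that the last has a half-turn. Then $h_b(\alpha)\le\alpha-\pi$ for some $\alpha$.

The relation in the fundamental group, together with the Poincaré–Hopf theorem, gives
$$\prod_{j=1}^g[A_j,B_j]\;h_1\cdots h_b=P-2\pi\chi(\overline C)$$
as maps of $\mathbb R$. Each $h_i$ has displacement less than $\pi$, and each commutator has displacement less than $2\pi$. If $(g,b)\ne(0,1)$, evaluating at the last $\alpha$ yields
$$2(2g-2+b)<2g+(b-1)-1,$$
which is impossible. So $\overline C$ is a disc, and the developed field ends at $h_1^{-1}(\alpha)=P^{-1}(\alpha)+2\pi$.

Two half-turns already use an angle $2\pi$. In that case there is no other turning, and every $P_k$ fixes $\lambda$. The form $\lambda$ is exact around each node, since it generates the circle action there. ∎

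## 4. Proof of Theorem 1

### 4.1. Rooted leaves

A centre–saddle point $p$ is a centre of the foliation of the surface $H$. Let $c_p(y)$, $0<y<y_p$, be the maximal family of hyperbolic circles around it, parametrized by the enclosed area.

If this family ended at another centre, it would fill an embedded symplectic sphere of square zero, contrary to $(\ast)$. So it converges into a saddle leaf, and the circles $c_p(y)$ are pairwise distinct. The circle action is free on these circles, since it is free on those near $p$. Thus $y$ is its moment map along the family.

Call a periodic leaf *rooted, of height $y_0$*, if all its hyperbolic circles have the form $c_p(y_0)$ and a single moment map near the leaf equals $y$ on all the corresponding families $c_p(y)$. Every periodic leaf in a box around a rooted leaf or a root leaf is rooted.

**Lemma 9.** *Every leaf containing a circle $c_p(y_0)$ is rooted.*

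*Proof.* By the last remark, the statement holds for small heights, and it passes from any height to slightly larger ones. It suffices to prove it at $y_0$ assuming it below $y_0$.

Take a box $W$ around the leaf, with moment map normalized by $c_p$. Fix $y_1<y_0$ in its range. Call a singular leaf of $W_{y_1}$ *good* if it is rooted for this moment map. The leaf through $c_p(y_1)$ is good. Since $W_{y_1}$ is connected, its singular leaves are linked by segments $a(y_1)<f<b(y_1)$ as in (3). We show that if one end of such a segment is good, so is the other.

The sides through the two ends meet at a tip, at a height in $(y_1,y_0]$. Follow the side through the good end. Being rooted is an open condition, and a limit of rooted leaves contains a limit of circles from one family $c_{p'}$. By the inductive hypothesis, the side is therefore rooted up to the tip, and the tip leaf contains a circle $c_{p'}(y)$ with $y>y_1$.

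For the same reason the side is rooted downwards, until it ends over a rooted leaf of smaller height or over a root leaf. This lower end is a half-turn, and it differs from the upper tip because the circles $c_{p'}(y)$ are pairwise distinct.

By Lemma 8 the chamber is a strip. Its other side starts at the same lower half-turn, so it is rooted there, with height given by the same function $y$. It contains no saddle leaf, so it stays rooted up to height $y_1$. Hence the other end is good.

All singular leaves of $W_{y_1}$ are thus good. Every hyperbolic circle in $W$ continues one in $W_{y_1}$, which proves the lemma. ∎

It follows that a side through a rooted leaf is rooted along its whole length. Its lower end is a half-turn, which we call a *floor*. Its upper end is a tip or a corner. By Lemma 8, a chamber has at most one floor. Either it is a strip, or both sides rising from its floor end at corners.

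At each floor choose positive integral affine coordinates $(x,y)$, with $y$ the height. Transport them up both sides. We have $\lambda=dy$ on the right side and $\lambda=-dy$ on the left side.

### 4.2. An inequality for one chamber

Consider a rooted side near a saddle leaf. Let $\Gamma$ be the sum of those bands of the adjacent tori that are not parallel to $dy$, each oriented so that $dy\wedge\gamma>0$. Define the *slope* $s$ of the side by
$$\frac{\Gamma}{dy\wedge\Gamma}=-dx+s\,dy.\tag{5}$$

Let $C$ be a chamber with a floor that is not a strip. Write $l_C$ and $r_C$ for the slopes at the upper ends of its left and right sides, and $N_C$ for its number of nodes.

**Lemma 10.** $l_C-r_C\le2N_C$.

*Proof.* Give $dy$ the angle $0$. The angle of $-dx+s\,dy$ lies in $(0,\pi)$ and decreases with $s$. Let $\alpha_l,\alpha_r$ be the angles for $s=l_C,r_C$.

Develop $\xi$ starting on the right side. By Lemma 8 it reaches the left side with angle $P^{-1}(\pi)$. By Lemma 7 it passes through $\alpha_r$ at the first corner and through $P^{-1}(\alpha_l)$ at the last corner.

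If these corners are distinct, then $\alpha_r\le P^{-1}(\alpha_l)\le\alpha_l$. The same holds if they coincide and $\theta=\pi$, because both sides then have the same $\Gamma$. In these cases $l_C\le r_C$.

Otherwise there is one corner, and $\theta=P^{-1}(\pi)<\pi$. Some $P_k$ then moves $dy$. Write its vanishing cycle as $-p\,dx+q\,dy$, with integers $p\ge1$ and $q$. Since $P\ge P_k$,
$$\alpha_l\ge P(0)\ge P_k(0),\qquad \alpha_r\le P^{-1}(\pi)\le P_k^{-1}(\pi).$$
By (2), $P_k(dy)$ has slope $q/p+1/p^2$, and $P_k^{-1}(-dy)$ has slope $q/p-1/p^2$. Hence
$$l_C-r_C\le 2/p^2\le2N_C.\qquad∎$$

### 4.3. Following the Euler number

Let $Y$ be a compact connected three-manifold with non-empty boundary and a fixed-point-free circle action with oriented quotient. A *framing* assigns to each boundary torus a rational class $\nu$ that projects to the oriented boundary circle. The relative Euler number is defined by
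$$\sum\nu=e(Y,\nu)\,[\text{orbit}]\quad\text{in }H_1(Y;\mathbb Q).$$
It is additive when tori with opposite framings are glued. If the result is closed, the sum is its usual Euler number.

For a rooted leaf $L$ without focus–focus points, let $Y_L$ be a small saturated neighbourhood of $L$ in its level of $y$. Orient the quotient by the reduced symplectic form. The boundary tori of $Y_L$ correspond to the sides passing through $L$. Frame them by $-dx$ on right sides of chambers and by $dx$ on left sides. Put
$$e(y)=\sum_{L\text{ rooted of height }y}e(Y_L).$$
This finite sum is defined for all but finitely many $y>0$, and it vanishes for large $y$. We compute its initial value and its jumps.

**Small heights.** Let $E'$ be the union of the components of $E$ containing centre–saddle points. For small $y$, the level of the normal moment map around $E'$ is its normal circle bundle. This level consists of the $Y_L$ and of thickened tori over horizontal segments. Each segment is next to a floor, with no node in between. Its framings $dx$ and $-dx$ therefore cancel, so
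$$e(0+)=E'\cdot E'.\tag{6}$$

**Crossing a rooted leaf.** Let $W$ be a box around a rooted leaf $L$ of height $y_0$. Frame $\partial W_y$ as above. The number $e(W_y)$ is constant on either side of $y_0$. At $y_0$ it changes by $\pm1$ for each focus–focus point of $L$, since these are fixed points with weights $(1,-1)$.

Up to collars, $W_y$ consists of pieces $Y_{L'}$ and of thickened tori over segments $a(y)<f<b(y)$.

* For $y>y_0$, such a segment has its floor in $W$, and it contributes zero.
* For $y<y_0$, it crosses a strip whose upper tip is in $W$. The two transports of $dx$ differ by the monodromy around the nodes of the strip. By (2) and Lemma 8, the contribution is $\pm$ the number of these nodes.

Only finitely many strips have nodes. So the contribution of $W$ to $e(y)$ is constant on each side of $y_0$, close to $y_0$. The absolute value of its jump is at most the number of focus–focus points in $L$ and in the strips with upper tip at $L$.

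**Reaching a saddle leaf.** For $y$ slightly below $y_0$, each remaining rooted leaf $L$ of height $y$ is close to a saddle leaf. Its circles belong to families with $y_p=y_0$. We claim that, with slopes as in (5),
$$e(Y_L)=\sum_{\text{left sides through }L}s\;-\sum_{\text{right sides through }L}s.\tag{7}$$

The leaf $L$ has a cell structure as in §3.2, and the boundary tori of $Y_L$ map cellularly into it. On each of these tori, the bands that collapse to hyperbolic circles cut it into annuli, which correspond to cylinders of $L$. Each cylinder corresponds to exactly two annuli, one on a right side and one on a left side.

By Lemma 6(b), the bands in $\Gamma$ cut every annulus in arcs running from one end to the other. There are exactly $dy\wedge\Gamma$ such arcs. They are edge paths determined by the cell structure of the cylinder. So they are the same, with the same orientations, for its two annuli.

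Since $L$ is connected, $dy\wedge\Gamma$ is the same on all boundary tori. Moreover the arcs cancel in pairs, so
$$\sum_{\rm right}\Gamma-\sum_{\rm left}\Gamma=0\quad\text{in }H_1(L)=H_1(Y_L).$$
Dividing by $dy\wedge\Gamma$ and substituting (5) proves (7).

Sum (7) over these leaves. A side that ends at a tip before height $y_0$ belongs to a strip, which has no nodes if $y$ is close enough to $y_0$. Both sides of this strip occur in the sum. They border the same set (4), so they have equal slopes and cancel. All other sides end at corners at height $y_0$, and each contributes $l_C$ or $-r_C$.

**Conclusion.** Let $N'$ count the focus–focus points in rooted leaves and in strips with a floor. Adding the finitely many jumps and using (6) and Lemma 10, we get
$$E'\cdot E'\le N'+\sum_C(l_C-r_C)\le N'+2\sum_CN_C\le2N.$$
Here $C$ runs over the chambers with a floor that are not strips.

The other components of $E$ have non-singular foliations, so they are tori. By $(\ast)$ their squares are non-positive. This proves (1), and hence Theorem 1 for all non-degenerate foliations. ∎

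## 5. Proofs of Corollary 2 and Theorem 3

*Proof of Corollary 2.* The congruence holds on every closed almost complex four-manifold, so Theorem 1 gives necessity. The toric system on $\mathbb{CP}^2$ realizes $(3,1)$.

A pair of Morse functions gives a non-degenerate system on a product of surfaces $\Sigma_g\times\Sigma_h$, and this system has a centre–centre point. A small toric blow-up at that point gives another non-degenerate system with a centre–centre point. After $k$ blow-ups we have $\sigma=-k$ and $(\chi+\sigma)/4=(g-1)(h-1)$. The latter can be any integer.

Finally, simply connected projective surfaces of general type with positive signature exist [12]. ∎

*Proof of Theorem 3.* Suppose that $M$ has a non-degenerate foliation. If $n=2$, then $\sigma>0$ and $c_1\cdot[\omega]<0$. This contradicts Theorem 1, since every symplectic form on $\mathbb{CP}^2$ has $c_1\cdot[\omega]>0$ by Taubes' theorem [13].

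Let $n>2$. Since $c_1\cdot[\omega]^{n-1}<0$, Lemma 5(a) shows that $H$ is non-empty. By Lemma 5(b), a component of its source is a closed symplectic $(2n-2)$-manifold with a non-degenerate foliation. Its real classes $c_1$ and $p_1$ are pulled back from $M$. It therefore satisfies the same hypotheses, and induction gives a contradiction.

A compact complex hyperbolic manifold has total real Chern class $(1-z)^{n+1}$, where $z$ is a positive multiple of the Kähler class. Thus $c_1=-(n+1)z$ and $p_1=(n+1)z^2$. Such manifolds exist for every $n$ [14]. ∎

## 6. Proof of Theorem 4

Put $G=\pi_1(M)$. In a torsion-free hyperbolic group, centralizers of non-trivial elements are cyclic. So are virtually cyclic subgroups, and subgroups with a non-trivial cyclic normal subgroup. Consequently, two commuting non-trivial subgroups generate a cyclic group.

Call a compact connected set *small* if it has a connected neighbourhood whose fundamental group has cyclic, possibly trivial, image in $G$. The union $Z$ of the non-small leaves is closed.

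We will construct a map from $M$ onto a compact metric space of dimension at most three, all of whose fibres are small. Pulling back a fine cover then gives an open cover of $M$ of multiplicity at most four, by sets whose fundamental groups have amenable image. By Gromov's vanishing theorem [15], such a cover forces the simplicial volume to vanish.

**Leaves in $Z$ without saddle–saddle points.** Such a leaf $K$ is not a point, a circle or a torus. Its critical set is compact, analytic and of dimension at most one. So its non-closed one-dimensional orbits end at points of rank zero.

If $K$ has a centre–saddle point, it is therefore a root leaf, and it has the circle action of §3.1. Otherwise $K$ has a two-dimensional orbit adjacent to a focus–focus point or to a critical circle. This orbit is a cylinder. At a focus–focus point this follows from the normal form. At a critical circle, the orbit has an annular end on which a Hamiltonian field of the system is nearly tangent to the core, so the Poincaré–Hopf theorem excludes a plane.

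The action integral over a generator of this cylinder is an analytic function of $F$ near $F(K)$. Its time-one flow is the identity on an open set, and hence on a connected saturated neighbourhood of $K$.

In both cases we obtain an effective circle action near $K$, unique up to sign. The orbits of these actions fit together on a saturated neighbourhood of any compact saturated part of $Z$ that avoids the saddle leaves.

**Saddle leaves in $Z$.** By Zung's decomposition theorem [5], such a leaf has a closed saturated neighbourhood $Q$ homeomorphic to $(S\times S')/\Phi$. Here $S$ and $S'$ are compact surfaces, each a neighbourhood of a saddle level of a Morse function. The finite group $\Phi$ acts freely and factorwise, and the leaves are the images of products of leaves.

The images of $\pi_1(S)$ and $\pi_1(S')$ in $G$ commute. Since the leaf is not small, one of them is trivial, say that of $S'$, and the other is not cyclic. The part of $Z$ in $Q$ is then the image of (critical level of $S$)$\,\times S'$.

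Make $S$ so thin that the circle orbits constructed above are defined near the image of $S\times\partial S'$. Each component of this image has two Seifert fibrations: one by these orbits, and one by the circles of $\partial S'$. It is orientable, has boundary, and its fundamental group is not virtually abelian. So the two fibrations are isotopic [16]. After changing the product structure in a collar, we may assume that they coincide.

**The quotient.** Choose an open saturated set $O\supset Z$ that meets each $Q$ exactly in the image of $\operatorname{int}S\times S'$, and on the rest of which the circle orbits are defined. Partition $M$ into:

1. the images of $\{s\}\times S'$, for $s\in\operatorname{int}S$;
2. the images of $c\times S'$, for components $c$ of $\partial S$;
3. the circle orbits in $O\setminus\bigcup Q$;
4. all remaining leaves.

Every member is small. Any Hausdorff limit of members lies in a single member, because $O$ is open and the fibrations match along $S\times\partial S'$. So the quotient is compact and metrizable.

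The four families give $\sigma$-compact subsets of the quotient, of dimensions at most $2$, $0$, $3$ and $2$. By the countable sum theorem, the quotient has dimension at most three. Hence $M$ has zero simplicial volume.

A compact complex hyperbolic surface has torsion-free hyperbolic fundamental group and positive simplicial volume [15]. Its blow-ups have the same fundamental group and map to it with degree one. This proves the last assertion. ∎
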